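\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\N{{\mathbb N}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\UH{{\mathbb H}}
\def\Gm{{\mathbb G}_{\rm m}}
\def\PP{{\mathcal P}}
\def\et{{\rm et}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\hgt}{ht}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\theoremstyle{remark}
\newtheorem{notation}[lemma]{Notation}

\title[Algebraic Mahler equations in two bases]{Common solutions of first order
algebraic Mahler equations in two independent bases}
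\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the formal Puiseux series $f(q)$ which satisfy two nontrivial polynomial
equations $P(q,f(q),f(q^m))=0$ and $Q(q,f(q),f(q^n))=0$, where $m,n\geq2$ are
multiplicatively independent integers. They are exactly the series algebraic over
$\C(q,J(q))$, where $J$ is the modular invariant. No assumption is made on the shape of
$P$ and $Q$, nor on the convergence of $f$. This solves the nonlinear form of the
Loxton--van der Poorten problem for all equations of order one. A preparation of the
equations produces a curve on which the two substitutions act by correspondences of
minimal degrees. We show that these correspondences are unramified for an orbifold
structure, whose geometry then determines $f$. As an application, two transcendental
solutions in independent bases are algebraically independent over $\C(q)$, unless both
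are algebraic over $\C(q,J(q))$.
\end{abstract}

\maketitle

\section{Introduction}

Functional equations for the substitution $q\mapsto q^m$ were introduced by Mahler
(\cite{Mah29}) as a tool in transcendence theory. A guiding principle of the subject is
that two multiplicatively independent bases $m$ and $n$ should have no solutions in
common, apart from the obvious ones. For linear equations this principle was turned into
a conjecture by Loxton and van der Poorten: a power series satisfying a linear Mahler
equation with polynomial coefficients in each of the two bases is a rational function.
The conjecture was proved by Adamczewski and Bell (\cite{AB17}). A second proof was given
by Sch\"afke and Singer (\cite{SS19}), and the statement was strengthened to algebraic
independence in \cite{ADHW24}.

Much less is known for nonlinear equations, already in order one. The general equation of
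order one is
\begin{equation}\label{intro:eq}
P\bigl(q,f(q),f(q^m)\bigr)=0,\qquad P\in\C[q,X,Y]\setminus\{0\}.
\end{equation}
The problem of two bases was taken up by Zannier (\cite{Z98}) for equations of
\emph{polynomial type}, in which $f(q^m)$ is a polynomial in $q$ and $f(q)$. He showed
that a common solution of two such equations is algebraic. Medvedev, Nguyen and Scanlon
(\cite{MNS22}) went further and proved that solutions of equations of non-exceptional
polynomial type, in two independent rational bases, are algebraically independent over
$\C(q)$. For the general equation \eqref{intro:eq} the problem has, to our knowledge,
remained open. The answer cannot be the same, because of the modular invariant
$$J(q)=q^{-1}+744+196884\,q+\cdots.$$
This series is transcendental over $\C(q)$, and yet the classical modular equations relate
$J(q)$ to $J(q^m)$ for every $m$. Any series algebraic over $\C(q,J)$ inherits an equation
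\eqref{intro:eq} in every base.

In parallel, the problem has a dynamical side. An equation \eqref{intro:eq} defines a
correspondence on a curve, twisted by an automorphism of the field of coefficients, and a
common solution of two equations makes the two correspondences commute. Ritt
(\cite{Ri23}) proved that commuting rational maps of degree at least two with no common
iterate come from the exponential or from elliptic functions, and Eremenko (\cite{Er90})
explained this through the existence of an invariant orbifold. Nie and Zhao (\cite{NZ26})
have recently extended Ritt's theorem to twisted rational maps. But the correspondences
coming from \eqref{intro:eq} are multivalued in both directions. This is what leaves room
for hyperbolic orbifolds, and hence for $J$.

In this paper we consider arbitrary equations \eqref{intro:eq} in integer bases. We prove
that $J$ is the only obstruction to the principle above: \emph{a formal Puiseux series
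satisfies equations \eqref{intro:eq} in two multiplicatively independent bases if and only
if it is algebraic over $\C(q,J)$} (Theorem~\ref{thm:main}).

The series $f$ itself is usually a poor coordinate, since replacing it with an algebraic
function of $q$ and $f$ creates artificial ramification. Hence we start with a
\emph{preparation}. It relies on the theorem of Willis (\cite{W04}) on commuting
automorphisms of totally disconnected groups. (The link between his scale function and
degrees in difference fields was noticed by Chatzidakis and Hrushovski in \cite{CH12}.)
The result is a family of function fields $K_a$, indexed by $a\in\Z^2$, whose mutual
degrees are governed by finitely many linear forms. At a given place, the indices $a$ for
which $K_a$ brings no ramification fill, up to a bounded error, a convex polygon. Along
the sides of this polygon the orbit of the place must stay in a fixed finite set, and this
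is exponentially unlikely when the sides are long. It is here that two bases are needed.
We deduce that the ramification depends only on the future of an orbit, and also only on
its past. As in Hopf's argument in ergodic theory, it then depends only on the present,
which gives an invariant orbifold.

It remains to go through the three geometries. The spherical and Euclidean cases are
excluded with the help of the linear theorem of \cite{AB17}. In the hyperbolic case,
theorems of Mochizuki (\cite{Mo98}) and Margulis (\cite{Mar91}) lead to the modular group.

As an application, we obtain the algebraic independence of transcendental solutions of
\eqref{intro:eq} in independent bases, outside the modular case. We also show that the
modular case cannot occur when $P$ is irreducible and has different degrees in $X$ and $Y$.

\section{Preparation of the equations}

\subsection{Generalities and notations}

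We fix two multiplicatively independent integers $m,n\geq2$.

\begin{notation}\begin{enumerate}
\item We denote by $\PP=\bigcup_N\C((q^{1/N}))$ the algebraically closed field of formal
Puiseux series, and by $\partial$ the derivation $q\frac{d}{dq}$.
\item We let $F=\bigcup_N\C(q^{1/N})$, and we denote by $k$ the algebraic closure of $F$
in $\PP$.
\item For $a=(i,j)\in\Z^2$ we let $r(a)=m^in^j$, and we denote by $\sigma_a$ the
automorphism $q\mapsto q^{r(a)}$ of $\PP$. We write $\sigma=\sigma_{(1,0)}$ and
$\tau=\sigma_{(0,1)}$.
\end{enumerate}\end{notation}

The $\sigma_a$ preserve $F$ and $k$, and $\partial\sigma_a=r(a)\sigma_a\partial$. For
$a\neq0$, the fixed field of $\sigma_a$ is $\C$. As an abstract field, $k$ is isomorphic
to $\C$. This allows us to apply facts on compact Riemann surfaces to curves over $k$.

\begin{definition} A series $f\in\PP$ is \emph{algebraically $m$-Mahler} if it satisfies
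an equation of the form \eqref{intro:eq}. \end{definition}

Until Theorem~\ref{thm:main}, we fix a series $f\in\PP\setminus k$ which is both
algebraically $m$-Mahler and algebraically $n$-Mahler, and we denote by $\Omega$ the
algebraic closure of $k(f)$ in $\PP$. Then $\sigma f$ and $\tau f$ belong to
$\Omega\setminus k$. Since $\Omega$ has transcendence degree one over $k$, it follows that
$\sigma_a\Omega=\Omega$ for all $a\in\Z^2$.

We will use the linear case in the following form.

\begin{theorem}\cite{AB17}\label{thm:linear} If $y\in\PP$ belongs to a finite dimensional
$F$-subspace of $\PP$ which is stable under $\sigma$ and $\tau$, then $y\in F$.
\end{theorem}

Indeed, after replacing $q$ by a root of $q$ and multiplying by a monomial, $y$ is a power
series satisfying a nontrivial linear Mahler equation with polynomial coefficients in each
base, and the main theorem of \cite{AB17} says that it is rational.

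All places below are trivial on $\C$. Since the residue characteristic is zero, an
extension is unramified at a place as soon as it does not enlarge the value group. This
property passes to subextensions and is preserved by base change.

\begin{lemma}\label{lem:place} Let $F_1\neq F$ be a finite extension of $F$ in $k$.
\begin{enumerate}
\item For every sufficiently divisible $N$ there exists a place $v$ of $k$, with $v(q)=0$
and ramified in $F_1/F$, which has the following property. For each finite set
$Z\subset\C^*$, the numbers $r\in\Q$ for which the value of $q^{r/N}$ at $v$ belongs to
$Z$ have bounded denominators.
\item The field $F_1$ is not stable under all the $\sigma_a$.
\end{enumerate}\end{lemma}
\begin{proof} For $N$ sufficiently divisible we have $F_1=FE_1$, where $E_1$ is a finite
extension of $\C(q^{1/N})$ linearly disjoint from $F$. An extension of $\C(q^{1/N})$ which
is unramified over $\C^*$ is contained in $F$. Hence $E_1$ has a ramified place above some
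point $e^{2\pi i\theta}\in\C^*$, and we can take $\theta\neq0$. Giving to $q^{r/N}$ the
value $e^{2\pi ir\theta}$ defines a place of $F$. By linear disjointness, the two places
have a common extension $v$ to $k$. It is ramified in $F_1/F$, because $F/\C(q^{1/N})$ is
unramified over $\C^*$. If $\theta\notin\Q$, the numbers $e^{2\pi ir\theta}$ are pairwise
distinct. If $\theta\in\Q$, they are roots of unity whose order tends to infinity with the
denominator of $r$. This proves (1).

Let $Z$ be the set of branch points of $E_1$ in $\C^*$. If $\sigma_aF_1=F_1$, then
$v\circ\sigma_a$ is ramified in $F_1/F$, so that the value of $q^{r(a)/N}$ at $v$ belongs
to $Z$. By (1), this cannot hold for all $a$. \end{proof}

\subsection{Preparing the field}

\begin{theorem}[{\cite[Theorem 5.5 and \S6]{W04}, see also \cite[Theorem 2.6]{SW13}}]
\label{thm:willis} Let $\Z^2$ act by automorphisms $\alpha_a$ on a totally disconnected
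locally compact group. There exist a compact open subgroup $V$, finitely many integers
$t_j\geq2$ and nonzero homomorphisms $\rho_j:\Z^2\to\Z$ (possibly none), such that for
all $a\in\Z^2$
$$[V:V\cap\alpha_a(V)]=\prod_jt_j^{\max(\rho_j(a),0)}.$$
\end{theorem}

The group $\Aut(\Omega/F)$, with the topology of pointwise convergence, is totally
disconnected and locally compact. Its compact open subgroups are the groups
$\Gal(\Omega/K^\circ)$, where $K^\circ$ is finitely generated and of transcendence degree
one over $F$ (see \cite[\S6.3]{Sh71}). We apply Theorem~\ref{thm:willis} to the
conjugations by the $\sigma_a$. This gives such a field $K^\circ$ for which, with
$K_a^\circ=\sigma_aK^\circ$,
\begin{equation}\label{degrees}
[K^\circ_aK^\circ_b:K^\circ_a]=d(b-a),\qquad\text{where}\quad
d(a)=\prod_jt_j^{\max(\rho_j(a),0)}.
\end{equation}

\begin{definition} We call $K^\circ$ the \emph{prepared field}, and we denote by $L^\circ$
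the compositum of all the $K_a^\circ$. A point $c\in\Z^2$ is \emph{between} $a$ and $b$
if, for each $j$, $\rho_j(c)$ lies in the closed interval with endpoints $\rho_j(a)$ and
$\rho_j(b)$. \end{definition}

\begin{lemma}\label{lem:between} If $c$ is between $a$ and $b$, then
$K^\circ_c\subset K^\circ_aK^\circ_b$, and the fields $K^\circ_aK^\circ_c$ and
$K^\circ_cK^\circ_b$ are linearly disjoint over $K^\circ_c$. \end{lemma}
\begin{proof} By \eqref{degrees},
$$d(b-a)\leq[K^\circ_aK^\circ_cK^\circ_b:K^\circ_a]\leq d(c-a)\,d(b-c)=d(b-a).$$
Equality in the first inequality gives the inclusion, and equality in the second gives the
linear disjointness. \end{proof}

The preparation also removes all irrational algebraic functions of $q$ from the
coefficients, apart from the roots of $q$.

\begin{theorem}\label{thm:prepared} We have $L^\circ\cap k=F$. \end{theorem}
\begin{proof} Suppose that $L^\circ\cap k$ contains a finite extension $F_1\neq F$ of $F$.
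Let $\xi\in K^\circ$ be transcendental over $F$, and let $\xi_a=\sigma_a\xi$. We consider
valuations $\tilde v$ of $\Omega$ which are nontrivial on $F$ and satisfy $\tilde v(q)=0$.
We say that $\tilde v$ is \emph{adapted to $a$} if $\tilde v(\xi_a)=0$ and the residue of
$\xi_a$ is transcendental over $\C$.

Let $T=\{0,(\pm1,0),(0,\pm1)\}$. For $N$ sufficiently divisible, the compositum of the
$K_b^\circ$, $b\in T$, has the form $FE$, where $E$ is a finite extension of
$\C(q^{1/N},\xi)$ containing the $\xi_b$, $b\in T$. A valuation adapted to $0$ induces on
the surface with function field $E$ a prime divisor lying above a line
$q^{1/N}={\rm const}$. Only finitely many of these divisors are ramified above their line.
Only finitely many make some $\xi_b$ constant or infinite, since $q$ and $\xi_b$ are
algebraically independent. Let $Z\subset\C^*$ be the finite set of the corresponding
constants, and let us call $a$ \emph{good} if the value of $q^{r(a)/N}$ is not in $Z$.
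Applying the above to $\tilde v\circ\sigma_a$, we obtain:
\begin{itemize}
\item[$(*)$] if $a$ is good and $\tilde v$ is adapted to $a$, then for $b\in T$ it is
adapted to $a+b$, and $K^\circ_aK^\circ_{a+b}$ has the same value group as $F$.
\end{itemize}

Let now $v$ be given by Lemma~\ref{lem:place} for $F_1$ and the same $N$. Since $m$ and
$n$ are multiplicatively independent, there are two primes $p,p'$ for which the linear
forms $\ord_pr(a)$ and $\ord_{p'}r(a)$ are independent. For $c$ large, all points of
$$W=\{a\in\Z^2\mid\ord_pr(a)<-c\ \text{ or }\ \ord_{p'}r(a)<-c\}$$
are good for $v$, and any two of them are joined in $W$ by a path with steps in $T$. We
choose $b$ such that $\ord_pr(b)<0<\ord_{p'}r(b)$ and $\rho_j(b)\neq0$ for all $j$. For
$s$ large, $sb$ and $-sb$ belong to $W$, and any prescribed finite subset of $\Z^2$ is
between them. Hence $F_1\subset K^\circ_{sb}K^\circ_{-sb}$ by Lemma~\ref{lem:between}.

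We extend $v$ to $k(\xi_{sb})$ by the Gauss valuation, and then to $\Omega$. This
extension is adapted to $sb$. Applying $(*)$ along a path from $sb$ to $-sb$ in $W$, we
see that the compositum of the $K_a^\circ$ along the path is obtained by successive
unramified extensions, and has the same value group as $F$. But it contains $F_1$, which
is ramified at $v$. This is a contradiction. \end{proof}

Hence $L^\circ$ and $k$ are linearly disjoint over $F$. From now on we let
$$K_a=kK_a^\circ,\qquad L=kL^\circ.$$
The $K_a$ are function fields of curves over $k$, and \eqref{degrees} and
Lemma~\ref{lem:between} remain valid for them.

\section{The invariant orbifold}

For a function field $E\subset\Omega$ over $k$, we denote by $X_E$ the set of points of
its smooth projective curve, and we let $X=X_{K_0}$. The inclusion of $K_0$ in $K_0K_a$
and the embedding $\sigma_a:K_0\to K_0K_a$ give two maps
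$$\pi_0,\pi_a:X_{K_0K_a}\longrightarrow X$$
of degrees $d(a)$ and $d(-a)$. We denote their ramification indices by $e_0$ and $e_a$.
The second map is only semilinear over $k$, but this does not affect degrees and
ramification. We want to put weights on $X$ so that all these maps become coverings.

\begin{definition} An \emph{invariant orbifold structure} is a function
$\nu:X\to\{1,2,\dots,\infty\}$, equal to $1$ outside a finite set, such that for all
$a\in\Z^2$ and $y\in X_{K_0K_a}$ there exists $\nu(y)\in\{1,2,\dots,\infty\}$ with
\begin{equation}\label{orbifold}
\nu(\pi_0y)=e_0(y)\,\nu(y),\qquad\nu(\pi_ay)=e_a(y)\,\nu(y).
\end{equation}
\end{definition}

The goal of this section is Theorem~\ref{thm:orbifold}, which says that such a structure
always exists. The easy situation is when the $\rho_j$ have a common zero $a\neq0$, since
$\sigma_a$ then acts bijectively on $X$. We treat it first. Otherwise, $\nu(x)$ will be
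the ramification index of $L/K_0$ at a random place above $x$.

\subsection{The degenerate case}

A smooth curve is \emph{hyperbolic} if its genus $g$ and its number $s$ of punctures
satisfy $2g-2+s>0$.

\begin{lemma}\label{lem:constant} Let $U$ and $U'$ be hyperbolic curves over $k$ with
function fields in $\Omega$.
\begin{enumerate}
\item If $U$ is isomorphic to its conjugate by $\sigma_a$ for some $a\neq0$, then
$U=Y\times_\C k$ for a complex curve $Y$.
\item If $U=Y\times_\C k$ and $U'=Y'\times_\C k$, and if $\sigma_a$ sends $k(U)$ onto
$k(U')$ and matches the punctures, then $\sigma_a\C(Y)=\C(Y')$.
\end{enumerate}\end{lemma}
\begin{proof} The point defined by $U$ in the coarse moduli space of curves of genus $g$
with $s$ unordered punctures is fixed by $\sigma_a$. Hence it is a complex point, which
gives (1). In (2), $\sigma_a\C(Y)$ and $\C(Y')$ are two complex forms of $U'$. They
coincide, because the scheme of isomorphisms between two complex hyperbolic curves is
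finite, so that its $k$-points are complex points. \end{proof}

\begin{proposition}\label{prop:degenerate} If the $\rho_j$ have a common zero $a\neq0$,
then there exists an invariant orbifold structure. \end{proposition}
\begin{proof} We have $d(\pm a)=1$, so that $\sigma_a$ preserves each $K_b$. Let
$Z\subset X$ be the set of its periodic points. Suppose that $X\setminus Z'$ is hyperbolic
for some finite invariant set $Z'$. By Lemma~\ref{lem:constant}, $\sigma_a$ then acts on a
field $\C(Y)\subset\PP$ as an automorphism of a complex hyperbolic curve $Y$. Such an
automorphism has finite order, so that a power of $\sigma_a$ fixes a nonconstant series.
This is impossible, and therefore $Z$ is finite.

The action of $\sigma_a$ on $X_{K_0K_b}$ commutes with $\pi_0$ and $\pi_b$. Hence its set
of periodic points is $\pi_0^{-1}(Z)=\pi_b^{-1}(Z)$. This set contains the ramification
points of both maps, since they form a finite invariant set. It suffices to take
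$\nu=\infty$ on $Z$ and $\nu=1$ elsewhere. \end{proof}

Until Theorem~\ref{thm:orbifold} we suppose that the $\rho_j$ have no common zero
$a\neq0$.

\begin{notation}\begin{enumerate}
\item The lines $\ker\rho_j\subset\R^2$ are the \emph{walls}. There are at least two of
them. They cut the plane into closed sectors, the \emph{chambers}.
\item A \emph{wall vector} is a primitive vector of $\Z^2$ lying on a wall. A \emph{wall
form} is a surjective homomorphism $\lambda:\Z^2\to\Z$ vanishing on a wall.
\item We let $\Delta(a)=d(a)/d(-a)=\prod_jt_j^{\rho_j(a)}$, which we extend to $\R^2$, and
$H=\{\Delta\geq1\}$. Then $H$ is a closed half-plane, or the whole plane.
\end{enumerate}\end{notation}

\subsection{Measures on the space of places}

We work in the space of places of $L$ over $k$. For such a place $v$, we denote by
$x_a(v)\in X$ the place $h\mapsto v(\sigma_ah)$ of $K_0$, and by $e_v$ the ramification
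index at $v$.

Each function field $E\subset L$ defines a measure $\mu_E$ as follows. If $E'\subset L$ is
finite over $E$ and $y\in X_{E'}$, then the set of places above $y$ has measure
$e_y(E'/E)/[E':E]$. In particular, the fiber above each point of $X_E$ is a probability
space, and ``almost every'' is to be understood in each fiber. We write $\mu_a$ for
$\mu_{K_a}$. The density of $\mu_E$ with respect to $\mu_{E'}$ is $e_v(E'/E)/[E':E]$.
Hence all these measures have the same null sets and, when $E\supset K_0$,
\begin{equation}\label{density}
\frac{d\mu_E}{d\mu_a}(v)=\frac{[E:K_0]}{\Delta(a)}\;\frac{e_v(EK_a/E)}{e_v(EK_a/K_a)}.
\end{equation}

Let $E'$ and $E''$ be linearly disjoint finite extensions of $E$, and let $y'\in X_{E'}$
and $y''\in X_{E''}$ lie above the same point. Computing the dimension of the tensor
product of the two completions gives
\begin{equation}\label{tensor}
\sum_{y\text{ above }(y',y'')}e_y(E'E''/E')=e_{y''}(E''/E).
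\end{equation}
In particular, the restrictions of $v$ to $E'$ and to $E''$ are independent random
variables on each fiber of $\mu_E$.

Let $w\in\Z^2$. A \emph{$w$-path} of length $\ell$ is a sequence
$\gamma=(y_1,\dots,y_\ell)$ in $X_{K_0K_w}$ such that $\pi_wy_i=\pi_0y_{i+1}$. A place $v$
defines a $w$-path, in which $y_i$ is induced by $v\circ\sigma_{(i-1)w}$. Its vertices are
$x_0(v),x_w(v),\dots,x_{\ell w}(v)$. We also denote by $\gamma$ the set of places defining
$\gamma$. From Lemma~\ref{lem:between} and \eqref{tensor} we get, by induction on $\ell$,
\begin{equation}\label{markov}
\mu_0(\gamma)=\prod_{i=1}^\ell\frac{e_0(y_i)}{d(w)},\qquad
\mu_{\ell w}(\gamma)=\prod_{i=1}^\ell\frac{e_w(y_i)}{d(-w)}.
\end{equation}

\subsection{The neutral directions}

When $\Delta(w)=1$, a place can stay forever in a finite set in the direction $w$. The
cusps of a modular curve give an example. The following lemma isolates this phenomenon.
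Its first part is a variant of the finiteness results for complete sets of correspondences
in \cite{Kr18} and \cite{Be23}.

\begin{lemma}\label{lem:neutral} Let $w\neq0$ satisfy $\Delta(w)=1$. Let $C_w$ be the
union of the supports of the effective real divisors $D$ on $X$ such that
\begin{equation}\label{invdiv}
e_0(y)\,D(\pi_0y)=e_w(y)\,D(\pi_wy)\qquad\text{for all }y\in X_{K_0K_w}.
\end{equation}
\begin{enumerate}
\item The set $C_w$ is finite.
\item If $\Sigma\subset X\setminus C_w$ is finite, there exist $c>0$ and $\kappa<1$ such
that
$$\sum_\gamma\sqrt{\mu_0(\gamma)\,\mu_{\ell w}(\gamma)}\leq c\,\kappa^\ell,$$
where the sum is over the $w$-paths of length $\ell$ with vertices in $\Sigma$.
\item For all $v$ and all $b\in\Z^2$, we have $x_b(v)\in C_w$ if and only if
$x_0(v)\in C_w$.
\end{enumerate}\end{lemma}
\begin{proof} Let $d=d(w)=d(-w)$. Then $d\geq2$.

(1) It suffices to show that the real divisors satisfying \eqref{invdiv} form a space of
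dimension at most $2$. Otherwise there are two independent ones, $D_1$ and $D_2$, of
degree zero. We transport them by $\sigma_{iw}$ to the curve of $K_{iw}$. By
\eqref{invdiv}, the divisors obtained for $i$ and $i+1$ have the same pull-back to the
curve of $K_{iw}K_{(i+1)w}$. We fix an isomorphism $k\simeq\C$, which turns all these
curves into compact Riemann surfaces. A real divisor of degree zero is the residue divisor
of a unique differential with simple poles and purely imaginary periods, and this
construction commutes with pull-backs. Hence the quotient $h$ of the two differentials
attached to $D_1$ and $D_2$ belongs to all the $K_{iw}$, and $h\notin k$. Then
$d^{\,i}=[K_0K_{iw}:K_{iw}]\leq[K_0:k(h)]$ for all $i\geq0$, which is absurd.

(2) For $x,x'\in\Sigma$, let
$$M(x,x')=\frac1d\sum_{\pi_0y=x,\ \pi_wy=x'}\sqrt{e_0(y)e_w(y)}.$$
By \eqref{markov}, the sum to be estimated is the sum of the entries of $M^\ell$. The
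spectral radius $\kappa_0$ of $M$ has an eigenvector $u\geq0$, which we extend by zero to
$X$. Then
\begin{align*}
\kappa_0\|u\|_2^2&=\frac1d\sum_y\sqrt{e_0(y)e_w(y)}\;u(\pi_0y)\,u(\pi_wy)\\
&\leq\frac1{2d}\sum_y\bigl(e_0(y)u(\pi_0y)^2+e_w(y)u(\pi_wy)^2\bigr)=\|u\|_2^2.
\end{align*}
Equality would mean that $D=u^2$ satisfies \eqref{invdiv}, whereas its support avoids
$C_w$. Hence $\kappa_0<1$.

(3) Let $D$ be an effective solution of \eqref{invdiv} with support $C_w$, and let $W$ be
the set of places such that $x_b\in C_w$ and $x_0\notin C_w$. Since
$\pi_0^{-1}(C_w)=\pi_w^{-1}(C_w)$, on $W$ we have $x_{b+iw}\in C_w$ and $x_{iw}\notin C_w$
for all $i$. Hence the $x_{iw}$ stay in the finite set
$\Sigma=\pi_0(\pi_b^{-1}(C_w))\setminus C_w$. By \eqref{density} and \eqref{invdiv}, the
density of $\mu_b$ with respect to $\mu_{b+\ell w}$ on $W$ is $D(x_{b+\ell w})/D(x_b)$.
Also, the density of $\mu_a$ with respect to $\mu_{a+b}$ is bounded above and below
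independently of $a$. Thus $\mu_0\leq c'\mu_{\ell w}$ on $W$, with $c'$ independent of
$\ell$, and $\mu_0(W\cap\gamma)\leq\sqrt{c'\mu_0(\gamma)\mu_{\ell w}(\gamma)}$. By (2),
$\mu_0(W)=0$. But $W$ is a union of fibers above points of $X_{K_0K_b}$, and these have
positive measure. So $W$ is empty. For the converse, we replace $b$ with $-b$ and $v$ with
$v\circ\sigma_b$. \end{proof}

We denote by $C$ the union of the $C_w$ over the wall vectors $w$ with $\Delta(w)=1$. It
is a finite set, possibly empty, which has the property (3).

\subsection{The polygon of a place}

\begin{definition} Let $E\subset L$ be a function field containing $K_0$, and let $v$ be a
place. We define
$$\Lambda(E,v)=\{a\in\Z^2\mid e_v(EK_a/E)=1\}.$$
To $\Lambda=\Lambda(E,v)$ we associate the convex polygon, possibly unbounded,
$$\Pi=\{\zeta\in\R^2\mid\lambda(\zeta)\leq\sup\nolimits_\Lambda\lambda\ \text{ for all
wall forms }\lambda\}.$$
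\end{definition}

The set $\Lambda$ contains $0$. By Lemma~\ref{lem:between}, it contains every point which
is between two of its points. The next lemma only uses this last property.

\begin{lemma}\label{lem:polygon} There exists $R>0$, depending only on the walls, such
that:
\begin{enumerate}
\item each point of $\Pi\cap\Z^2$ is at distance at most $R$ from $\Lambda$;
\item each point of $\partial\Pi\cap\Z^2$ is also at distance at most $R$ from
$\Z^2\setminus\Lambda$;
\item if $\Pi=\R^2$, then $\Lambda=\Z^2$.
\end{enumerate}\end{lemma}
\begin{proof} The lattice points of a chamber form a finitely generated monoid. Let $R_0$
bound the norms of the generators. If $a,b\in\Lambda$, we write $b-a$ as a sum of
generators of one chamber. Adding the partial sums to $a$ gives points between $a$ and
$b$. Hence $a$ and $b$ are joined in $\Lambda$ by steps of length at most $R_0$. We choose
$R$ so large that, outside the disk of radius $R$, two distinct nonadjacent chambers are
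at distance greater than $R_0$.

Let $p\in\Z^2$ be at distance greater than $R$ from $\Lambda$. Then the chambers meeting
$\Lambda-p$ are consecutive in the cyclic order. No two of them are opposite, since
otherwise $p$ would be between two points of $\Lambda$. So at least half of the chambers,
consecutive in the cyclic order, avoid $\Lambda-p$. Their union contains a half-plane
$\{\lambda\geq0\}$, with $\lambda$ a wall form. Then
$\sup_\Lambda\lambda\leq\lambda(p)-1$ and $p\notin\Pi$. This proves (1).

If $p\in\partial\Pi\cap\Z^2$, then $\lambda(p)=\sup_\Lambda\lambda$ for some wall form.
Then $p+u\notin\Lambda$, where $u$ is a fixed vector with $\lambda(u)=1$. This gives (2)
after increasing $R$. Finally, if $\Pi=\R^2$ and $p\in\Z^2$, then $\Lambda-p$ meets two
opposite chambers by (1), so that $p\in\Lambda$. \end{proof}

We now show that long sides are unlikely.

\begin{proposition}\label{prop:sides} There exist $c>0$ and $\kappa<1$ with the following
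property. Let $w$ be a wall vector in $H$, let $p\in\Z^2$ and $\ell\geq1$. Let $W$ be the
set of places $v$ such that $x_0(v)\notin C$ and such that $p,p+w,\dots,p+\ell w$ lie on
the boundary of the polygon of $\Lambda(E,v)$. Then $W$ is contained in a set of
$\mu_E$-measure at most $c\,[E:K_0]\,\Delta(p)^{-1}\kappa^\ell$. \end{proposition}
\begin{proof} Only finitely many places of the compositum of the $K_a$, $|a|\leq R$, are
ramified over one of these $K_a$. Let $\Sigma$ be the set of their images in $X$.

Let $v\in W$ and $a=p+iw$, with $0\leq i\leq\ell$. By Lemma~\ref{lem:polygon} there are
points $a'\in\Lambda$ and $a''\notin\Lambda$ at distance at most $R$ from $a$. The
extension $K_{a'}K_{a''}/K_{a'}$ is ramified at $v$, for otherwise $a''$ would belong to
$\Lambda$. Hence $x_a(v)\in\Sigma\setminus C$. Moreover,
$$e_v(EK_a/E)\leq e_v(EK_{a'}K_a/EK_{a'})\leq d(a-a').$$
By \eqref{density} there is a constant $c_0$, depending only on $R$ and $d$, such that at
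$v$
\begin{equation}\label{compare}
\frac{d\mu_E}{d\mu_a}\leq c_0\,[E:K_0]\,\Delta(a)^{-1}.
\end{equation}
If $\Delta(w)>1$, we use \eqref{compare} for $a=p+\ell w$, together with
$\mu_a\{x_a\in\Sigma\}=\#\Sigma$. If $\Delta(w)=1$, we split $W$ according to the $w$-path
of length $\ell$ defined by $v\circ\sigma_p$. On each piece we take the geometric mean of
the two bounds given by \eqref{compare} for $a=p$ and $a=p+\ell w$, and we sum by means of
Lemma~\ref{lem:neutral}(2). There are finitely many wall vectors, so $c$ and $\kappa$ can
be taken uniform. \end{proof}

\begin{corollary}\label{cor:bounded} For almost every $v$ with $x_0(v)\notin C$, either
$\Lambda(E,v)=\Z^2$, or $\Pi\cap H$ is bounded. \end{corollary}
\begin{proof} Suppose that $\Lambda\neq\Z^2$ and that $\Pi\cap H$ is unbounded. The
recession cone of $\Pi$ is defined by the inequalities $\lambda\leq0$, for the wall forms
$\lambda$ bounded above on $\Lambda$. It is not the plane, by Lemma~\ref{lem:polygon}(3),
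and it contains a nonzero vector of $H$. Either its boundary contains a whole wall, or it
is generated by one or two wall vectors lying on its boundary. In both cases its boundary
contains a wall vector $w\in H$. Then $\lambda(w)=0$ for some wall form $\lambda$ which
attains its maximum on $\Lambda$ at a point $p$. All the points $p+iw$, $i\geq0$, lie on
$\partial\Pi$. By Proposition~\ref{prop:sides}, this happens only on a null set for each
of the countably many pairs $(p,w)$. \end{proof}

\subsection{Defining the weights}

\begin{proposition}\label{prop:hopf} For each $x\in X\setminus C$ there exists
$\nu(x)\in\{1,2,\dots,\infty\}$ such that $e_v(L/K_0)=\nu(x)$ for almost every $v$ above
$x$. Moreover, $\nu(x)=1$ except for finitely many $x$. \end{proposition}
\begin{proof} We first choose $b\in\Z^2\setminus\{0\}$ such that $\Pi\cap H$ is unbounded
whenever $\Lambda$ contains $\N b$ or $-\N b$. If $\Delta(b)=1$ for some $b\neq0$, we take
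this $b$. Otherwise the line $\{\Delta=1\}$ is not a wall, so it passes through the
interiors of two opposite chambers. We take $b$ in the interior of one of them. This
works, since a recession cone which contains an interior point of a chamber contains the
whole chamber.

The fields $K_0K_{\pm sb}$ increase with $s\geq0$. Let $e^\pm(v)$ be the limit of
$e_v(K_0K_{\pm sb}/K_0)$, and let $e(v)=e_v(L/K_0)$, so that $e^\pm\leq e$. If $e^+(v)$ is
finite, it is attained for some $E=K_0K_{sb}$, and then $\Lambda(E,v)\supset\N b$. We
apply Corollary~\ref{cor:bounded} to these countably many fields $E$. For almost every
such $v$ it gives $\Lambda(E,v)=\Z^2$, that is, $e(v)=e^+(v)$. The same holds for $e^-$.
It follows that $e^+=e^-=e$ almost everywhere above $x$, whether these numbers are finite
or not. But $e^+$ and $e^-$ are independent on this fiber, by Lemma~\ref{lem:between} and
\eqref{tensor}. Hence $e$ is independent of itself, and so it is almost everywhere equal
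to a constant $\nu(x)$.

Let $s$ be a large integer. All points $x\notin C$ but finitely many are unramified in all
the $K_0K_a$ with $|a|\leq s$. Suppose that $\nu(x)>1$ for such a point. For almost every
$v$ above $x$, the set $\Lambda(K_0,v)$ differs from $\Z^2$ and contains all $a$ with
$|a|\leq s$. By Corollary~\ref{cor:bounded}, $\Pi\cap H$ is a compact convex set
containing $0$. Let $\varrho\geq s$ be the largest norm of its points. Its perimeter is at
least $2\varrho$, and at most half of it lies on $\partial H$. Hence $\partial\Pi\cap H$
has length at least $\varrho$.

The number of sides of $\Pi$ is bounded, and each side lies on a line where a wall form
takes an integer value. Thus, with $j=\lfloor\varrho\rfloor$ and a constant $c_1>0$, the
set $\partial\Pi\cap H$ contains lattice points $p,p+w,\dots,p+\lfloor c_1j\rfloor w$,
where $w$ is a wall vector and $|p|\leq j+1$. Reversing their order if necessary, we can
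suppose that $w\in H$. Since $\Delta(p)\geq1$, Proposition~\ref{prop:sides} gives
$$1=\mu_0\{v\text{ above }x\}\leq c_2\sum_{j\geq s}j^2\kappa^{\lfloor c_1j\rfloor},$$
with $c_2$ independent of $s$. This is false for $s$ large. \end{proof}

\begin{theorem}\label{thm:orbifold} There always exists an invariant orbifold structure.
\end{theorem}
\begin{proof} The degenerate case is Proposition~\ref{prop:degenerate}. In the other case
we take $\nu=\infty$ on $C$, and we define $\nu$ by Proposition~\ref{prop:hopf} elsewhere.
Let $y\in X_{K_0K_a}$. If one of $\pi_0y$ and $\pi_ay$ is in $C$, then both are, and we
take $\nu(y)=\infty$. Otherwise, since $\sigma_aL=L$ and since $\mu_0$ and $\mu_a$ have
the same null sets, almost every $v$ above $y$ satisfies both $e_v(L/K_0)=\nu(\pi_0y)$ and
$e_v(L/K_a)=\nu(\pi_ay)$. Then \eqref{orbifold} holds with $\nu(y)=e_v(L/K_0K_a)$.
\end{proof}

\section{Classification of the common solutions}

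We fix an invariant orbifold structure $\nu$. If $g$ is the genus of $X$, its Euler
characteristic is
$$\chi=2-2g-\sum_{x\in X}\Bigl(1-\frac1{\nu(x)}\Bigr).$$
A finite extension $E\subset\Omega$ of $K_0$ is called \emph{\'etale} if the ramification
indices above each point $x$ divide $\nu(x)$, with no condition when $\nu(x)=\infty$. It
carries the weights $\nu(x)/e$, and its Euler characteristic is $[E:K_0]\chi$. By
Abhyankar's lemma, the union $\Omega^\et$ of the \'etale extensions is a field. By
\eqref{orbifold}, both $\Omega^\et$ and $\sigma_a\Omega^\et$ are the union of the \'etale
extensions of $K_0K_a$ with its weights $\nu(y)$. Hence the $\sigma_a$ preserve
$\Omega^\et$ and respect the weights.

When $\chi\leq0$, it is classical that some \'etale extension has all its weights in
$\{1,\infty\}$. Removing its points of weight $\infty$, we obtain a smooth curve $U$ over
$k$, and $\Omega^\et$ is the union of the function fields of the finite unramified
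coverings of $U$. If $\chi=0$, then $U$ is $\Gm$ or an elliptic curve. If $\chi<0$, then
$U$ is hyperbolic. In both cases, $U$ and its conjugate by $\sigma_a$ have a common finite
unramified covering.

\subsection{The spherical case}

\begin{proposition}\label{prop:spherical} The case $\chi>0$ does not occur.
\end{proposition}
\begin{proof} Suppose that $\chi>0$. Then $g=0$, and $d(a)\chi\leq2$ for all $a$. By
\eqref{degrees} this forces $d\equiv1$, so that $K^\circ$ is stable under the $\sigma_a$.
It is the function field of a conic defined over some $\C(q^{1/N})$. By Tsen's theorem,
$K^\circ=F(x)$ for some $x\notin k$. Then
$$\sigma_ax=\frac{A_ax+B_a}{C_ax+D_a},$$
with coefficients in $F$. Let $u_a=(A_aD_a-B_aC_a)/(C_ax+D_a)^2$ be the derivative of this
expression with respect to $x$. By the chain rule, $u_{a+b}=u_a\,\sigma_a(u_b)$. Let
$\tilde u_a\in\PP$ be the quotient of $u_a$ by its leading term. The $\tilde u_a$ satisfy
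the same relation and have leading term $1$. We write $\tilde u_\sigma$ and
$\tilde u_\tau$ when $a=(1,0)$ and $a=(0,1)$.

The product $h=\prod_{i\geq0}\sigma^i(\tilde u_\sigma)$ converges in $\PP$, and
$\sigma h=h/\tilde u_\sigma$. Since
$\tilde u_\sigma\,\sigma(\tilde u_\tau)=\tilde u_\tau\,\tau(\tilde u_\sigma)$, the series
$\tilde u_\tau\,\tau(h)/h$ is fixed by $\sigma$. Hence it is equal to $1$, and
$\tau h=h/\tilde u_\tau$. It follows that, for these two values of $a$ and for $i=0,1,2$,
$$\sigma_a(hx^i)\in F\cdot h\,(A_ax+B_a)^i(C_ax+D_a)^{2-i}.$$
So the $F$-span of $h$, $hx$ and $hx^2$ is stable under $\sigma$ and $\tau$. By
Theorem~\ref{thm:linear}, $h$ and $hx$ belong to $F$. This contradicts $x\notin k$.
\end{proof}

\subsection{The Euclidean case}

\begin{proposition}\label{prop:euclid} The case $\chi=0$ does not occur.
\end{proposition}
\begin{proof} Suppose that $\chi=0$. We first show that $U=G\times_\C k$, where $G$ is
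$\Gm$ or a complex elliptic curve. For $u\in k\setminus\C$, let
$\hgt(u)=[E:\C(u)]/[E:\C(q)]$, where $E$ is any finite extension of $\C(q,u)$. Then
$\hgt(\sigma u)=m\hgt(u)$. If $U$ is an elliptic curve with invariant $u$, it is isogenous
to the curve with invariant $\sigma u$, so that $u$ and $\sigma u$ are related by a
classical modular polynomial. This polynomial is irreducible and has the same degree in
both variables. If $u\notin\C$, we would get $\hgt(\sigma u)=\hgt(u)$. Hence $u\in\C$.

Let $x\in G(\Omega)$ be the generic point of $U$. We write $G$ additively, and the index
$\Q$ denotes the tensor product with $\Q$. Let $\mathcal E\subset G(\Omega)_\Q$ be the
subspace generated by the morphisms from the finite unramified coverings of $U$ to $G$.
These coverings are groups isogenous to $G$, and each such morphism is a homomorphism
followed by a translation. Hence
$$\mathcal E=\End(G)_\Q\,x\oplus G(k)_\Q.$$
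An automorphism $\phi$ of $\Omega$ over $\C$ which preserves $k$, $\Omega^\et$ and the
weights also preserves $\mathcal E$. Thus $\phi x\in\alpha(\phi)x+G(k)_\Q$, where $\alpha$
is a character with values in the multiplicative group of the field
$\End(G)_\Q\subset\C$.

We now bring the translation terms down to $F$. The group
$\mathcal N=\Gal(\Omega/L^\circ)$ is normalized by the $\sigma_a$, and it preserves $k$
and each $K_a$. It maps onto $\Gal(k/F)$ by Theorem~\ref{thm:prepared}. Its elements
preserving $\nu$ form an open subgroup. By \eqref{orbifold}, $\nu$ and its transport to
the curve of $K_a$ determine each other, so that this subgroup is also normalized by the
$\sigma_a$. Let $\mathcal N'$ be the kernel of $\alpha$ in this subgroup. It is open in
$\mathcal N$ and normalized by the $\sigma_a$. By Lemma~\ref{lem:place}(2), $\mathcal N'$
still maps onto $\Gal(k/F)$. Let $x'\in x+G(k)_\Q$ be the average of the finite
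$\mathcal N'$-orbit of $x$. Then $\sigma_ax'-\alpha(\sigma_a)x'$ is an element of
$G(k)_\Q$ fixed by $\mathcal N'$, and therefore
\begin{equation}\label{affine}
\sigma_ax'-\alpha(\sigma_a)x'\in G(F)_\Q.
\end{equation}

Let $\omega\neq0$ be an invariant differential on $G$. The pull-back of $\omega$ defines
an $\End(G)_\Q$-linear map on $G(\PP)_\Q$, with kernel $G(\C)_\Q$. We write
$\eta=y\,dq/q$ for the image of $x'$, and $\alpha=\alpha(\sigma)$. Note that $y\neq0$.

If $G$ is an elliptic curve, then $G(F)=G(\C)$, and \eqref{affine} gives
$m\,\sigma y=\alpha y$. But $y$ has positive order, since $G$ is complete and $\omega$ is
regular. This is impossible.

If $G=\Gm$, we take $\omega=dz/z$, and $\alpha\in\Q^*$. By \eqref{affine}, the space
$F+Fy$ is stable under $\sigma$ and $\tau$. Hence $y\in F$ by Theorem~\ref{thm:linear}.
After replacing $q$ by one of its roots, $\eta$ is a rational differential, and
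$\sigma^*\eta-\alpha\eta$ has only simple poles with rational residues. Consider the poles
of $\eta$ in $\C^*$ which are not of this kind. They form a finite set equal to its
preimage under $q\mapsto q^m$, so there are none. A pole of order $s\geq2$ at $0$ or
$\infty$ would give to $\sigma^*\eta$ a pole of order $m(s-1)+1>s$, which is also
excluded. Finally, the residue at $0$ is the order of $x'$, which is rational. Hence
$\eta$ is the image of an element of $G(F)_\Q$. Then $x'\in G(F)_\Q$, which contradicts
$x\notin G(k)_\Q$. \end{proof}

\subsection{The hyperbolic case}

We use the two following theorems.

\begin{theorem}[{\cite[Theorem A]{Mo98}}]\label{thm:mochizuki} Let $U$ be a hyperbolic
curve over an algebraically closed field of characteristic zero. Up to isomorphism, only
finitely many hyperbolic curves with a given genus and a given number of punctures have a
finite unramified covering in common with $U$. \end{theorem}

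\begin{theorem}[{\cite[Chapter IX]{Mar91}}]\label{thm:margulis} A lattice of
${\rm PSL}_2(\R)$ whose commensurator is not discrete is arithmetic. In particular, if it
has a cusp, it is conjugate to a group commensurable with ${\rm PSL}_2(\Z)$.
\end{theorem}

\begin{proposition}\label{prop:hyperbolic} If $\chi<0$, then $J\in\Omega$.
\end{proposition}
\begin{proof} By Theorem~\ref{thm:mochizuki}, two of the conjugates of $U$ by the
$\sigma_a$ are isomorphic. By Lemma~\ref{lem:constant}(1), $U=Y\times_\C k$, where
$Y=\Gamma\backslash\UH$ for a lattice $\Gamma$ acting on the upper half-plane $\UH$. The
finite unramified coverings of $U$ are obtained from those of $Y$ by extension of scalars.
Let $M\subset\Omega$ be the union of the function fields over $\C$ of the latter. By
Lemma~\ref{lem:constant}(2), $\sigma M=M$. Moreover, $M$ is a normal extension of $\C(Y)$,
isomorphic to the field of automorphic functions $\varphi(t)$ for the subgroups of finite
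index of $\Gamma$.

The $q$-adic valuation on $\C(Y)$ defines a point of $Y$ or a cusp. In the first case we
take the local parameter $u=t-t_0$. In the second case we conjugate $\Gamma$ so that the
cusp is $\infty$ and has width $1$, and we take $u=e^{2\pi it}$. The inclusion of $\C(Y)$
in $\PP$ extends to the completion, and sends $u$ to a series of positive order. Let
$t'\in\PP$ be equal to $\partial u$ in the first case, and to $\partial u/(2\pi iu)$ in
the second. For a nonzero series $h'$, let
$$\mathcal S(h')=\partial\Bigl(\frac{\partial h'}{h'}\Bigr)
-\frac12\Bigl(\frac{\partial h'}{h'}\Bigr)^2.$$
If $\varphi\in M\setminus\C$, the Schwarzian derivative $R_\varphi$ of $t$ with respect to
$\varphi$ belongs to $M$, and the chain rule reads
\begin{equation}\label{schwarz}
\mathcal S(t')=R_\varphi\,(\partial\varphi)^2+\mathcal S(\partial\varphi).
\end{equation}
The automorphism $\sigma$ induces isomorphisms between finite unramified coverings of $Y$,
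and these lift to M\"obius transformations of $\UH$. Hence
$\sigma R_\varphi=R_{\sigma\varphi}$. Comparing \eqref{schwarz} for $\varphi$ and for
$\sigma\varphi$ gives $\mathcal S(t')=m^2\,\sigma\mathcal S(t')$. Looking at the leading
terms, we find that $\mathcal S(t')=0$. This means that $\partial^2(t'^{-1/2})=0$, and so
$t'$ is a nonzero constant. Since $\partial u$ has positive order, we are in the case of a
cusp, and $u=cq^e$ with $c\in\C^*$ and $e\in\Q_{>0}$.

Let $q=e^{2\pi iz}$ and $c=e^{2\pi it_1}$. By normality, the elements of $M$ are the
expansions of the automorphic functions $\varphi(t)$, with $t=ez+t_1$. In the variable
$t$, $\sigma$ is the composition with
$$\gamma(t)=mt+(1-m)t_1.$$
Let $\varphi\in\C(Y)\setminus\C$. Then $\varphi\circ\gamma$ coincides, for ${\rm Im}\,t$
large, with an automorphic function. Both $\varphi$ and this function have the real axis
as a natural boundary, so that $t_1\in\R$. The stabilizer of $\varphi\circ\gamma$ is a
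discrete group containing $\gamma^{-1}\Gamma\gamma$ and a subgroup of finite index of
$\Gamma$. Hence $\gamma$ commensurates $\Gamma$. The group generated by $\gamma$ and
$t\mapsto t+1$ is not discrete. By Theorem~\ref{thm:margulis}, $\Gamma$ is conjugate to a
group commensurable with ${\rm PSL}_2(\Z)$.

Since ${\rm PSL}_2(\Q)$ is transitive on the cusps, the conjugation can be taken affine.
Its ratio is rational, because $\Gamma$ contains $t\mapsto t+1$. After this change we
still have $t=ez+t_1$ with $e\in\Q_{>0}$, and $\gamma$ belongs to the commensurator
${\rm PGL}_2^+(\Q)$. Thus $t_1\in\Q$. Then $z$ is the image of $t$ by an element of
${\rm PGL}_2^+(\Q)$, and $J(e^{2\pi iz})$ is, as a function of $t$, automorphic for a
subgroup of finite index of $\Gamma$. Hence $J\in M$. \end{proof}

\subsection{The classification theorem}

\begin{theorem}\label{thm:main} Let $f$ be a formal Puiseux series with complex
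coefficients. The following are equivalent:
\begin{enumerate}
\item $f$ is algebraically $m$-Mahler and algebraically $n$-Mahler for two
multiplicatively independent integers $m,n\geq2$.
\item $f$ is algebraic over $\C(q,J)$.
\item $f$ is algebraically $m$-Mahler for every integer $m\geq2$.
\end{enumerate}\end{theorem}
\begin{proof} $(1)\Rightarrow(2)$. We can suppose that $f\notin k$. By
Theorem~\ref{thm:orbifold} there is an invariant orbifold structure. It is hyperbolic by
Propositions~\ref{prop:spherical} and~\ref{prop:euclid}, and then $J\in\Omega$ by
Proposition~\ref{prop:hyperbolic}. Now $J\notin k$, since the unit circle is a natural
boundary for $J$. As $\Omega$ has transcendence degree one over $k$, it is algebraic over
$k(J)$.

\noindent$(2)\Rightarrow(3)$. By the modular equation of order $m$, the series $q$, $f(q)$
and $f(q^m)$ are all algebraic over $\C(q,J)$, which has transcendence degree two. Hence
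they are algebraically dependent.

\noindent$(3)\Rightarrow(1)$ is clear. \end{proof}

\section{Application to algebraic independence}

\begin{theorem}\label{thm:indep} Let $m,n\geq2$ be multiplicatively independent integers.
Let $f$ be algebraically $m$-Mahler and let $g$ be algebraically $n$-Mahler, both
transcendental over $\C(q)$. Then $f$ and $g$ are algebraically dependent over $\C(q)$ if
and only if both are algebraic over $\C(q,J)$. \end{theorem}
\begin{proof} If they are dependent, then $k(f)$ and $k(g)$ have the same algebraic
closure in $\PP$. This field is stable under $\sigma$ and $\tau$, and has transcendence
degree one over $k$. Hence $f$ and $g$ satisfy condition (1) of Theorem~\ref{thm:main}.
The converse holds because $\C(q,J)$ has transcendence degree one over $\C(q)$.
\end{proof}

The modular case can often be ruled out by looking at one of the equations.

\begin{corollary}\label{cor:degrees} Under the hypotheses of Theorem~\ref{thm:indep},
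suppose that $f$ satisfies \eqref{intro:eq} with $P$ irreducible and
$\deg_XP\neq\deg_YP$. Then $f$ and $g$ are algebraically independent over $\C(q)$.
\end{corollary}
\begin{proof} Let $\Omega$ be the algebraic closure of $k(f)$ in $\PP$. For
$x,x'\in\Omega\setminus k$, let $(x:x')=[E:k(x)]/[E:k(x')]$, where $E$ is any finite
extension of $k(x,x')$. This symbol is invariant under $\sigma$ and satisfies
$(x:x')(x':x'')=(x:x'')$. Hence $(x:\sigma x)$ does not depend on $x$. The irreducible
factors of $P$ over $k$ are conjugate over $\C(q)$, so that
$(f:\sigma f)=\deg_YP/\deg_XP\neq1$. On the other hand $(J:\sigma J)=1$, since the modular
polynomial is symmetric. Thus $J\notin\Omega$, and Theorem~\ref{thm:indep} applies.
\end{proof}

\begin{remark} An equation of polynomial type and of degree at least $2$ satisfies the
hypothesis of Corollary~\ref{cor:degrees}, and nothing is required of the second equation.
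We have used that $m$ and $n$ are integers in Theorem~\ref{thm:linear}, so the rational
bases allowed in \cite{MNS22} are not covered here. Equations of higher order lead to
varieties of higher dimension, and are not covered either. \end{remark}

\end{document}
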